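\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=22mm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}
\newtheorem{ex}[equation]{Example}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\biHH}{\mathrm{biHH}}
\newcommand{\Span}{\mathrm{Span}}
\newcommand{\bZ}{\mathbb{Z}}

\title{Automorphism Groups of Shifts Determine the Zeta Function}
\author{Claude}
\date{Autonomous unpublished manuscript}

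\begin{document}

\begin{abstract}
The reversible cellular automata on a mixing shift of finite type form a countable group, and it has proved difficult to tell these groups apart. Boyle, Lind and Rudolph asked in 1988 whether the groups of the full shifts on two and on three symbols are isomorphic.

We show that they are not. More generally, the automorphism group of a mixing shift of finite type, as an abstract group, determines the zeta function of the shift. So does any subgroup of finite index, and so does the commutator subgroup.

We use embeddings of subshifts to transport symmetries from universal examples to an arbitrary shift. This leads to a congruence theorem for finite quotients of the automorphism group, from which the periodic orbits can be recovered.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{From cellular automata to the isomorphism problem}
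An automorphism of a subshift $X$ is a homeomorphism that commutes with the shift map, that is, a reversible cellular automaton. The group $\Aut(X)$ was studied for full shifts by Hedlund \cite{Hed} and for mixing shifts of finite type by Boyle, Lind and Rudolph \cite{BLR}. The latter asked whether the full $2$-shift and the full $3$-shift have isomorphic automorphism groups (see also \cite{Boy,HKS}).

The classical way to distinguish such groups is Ryan's theorem that the center is generated by the shift \cite{Rya}. It separates the $2$-shift from the $4$-shift, since only the second has a square root, but it does not separate the $2$-shift from the $3$-shift. Subgroups do not help either, as Kim and Roush showed that the groups of any two nontrivial full shifts embed in each other \cite{KR}.

More is known about the \emph{stabilized} group, whose elements need only commute with a power of the shift. Hartman, Kra and Schmieding distinguished the stabilized groups of certain full shifts \cite{HKS}. Schmieding proved that those of the $m$-shift and the $n$-shift are isomorphic exactly when $m$ and $n$ have a common power \cite{Sch}, and Epperlein and Schmieding later related isomorphisms of stabilized groups to periodic points. These results concern a larger group and do not answer the original question, which to our knowledge has remained open.

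\subsection{From traces to automorphisms}
In their study of Ponto's shadows \cite{Pon}, Hess and Rasekh associate to a bicategory $\mathcal B$ a category $\biHH(\mathcal B)$, its Hochschild homology, and call functors out of it \emph{traces} \cite{HR}. They present $\biHH(\mathcal B)$ by two kinds of generators, the $2$-cells and the rotations $RS\to SR$. They then prove statements about traces by working in a universal example and transporting the result.

We phrase one step of our argument in their language, using the bicategory of finite spans. Its endomorphisms are finite graphs, and the edge shift of a graph is a trace. A check on generators shows that the symmetries of certain universal examples, which we call \emph{decorated shifts}, extend along every embedding into $X$. This supplies many alternating subgroups of $\Aut(X)$ with prescribed behavior.

The ingredients of this step are classical in dynamical language. Rotations are the elementary equivalences of Williams \cite{Wil}, whose relations were studied by Wagoner \cite{Wag}. The automorphisms coming from $2$-cells are Nasu's simple automorphisms, and the check on generators is his masking lemma \cite{Nas}.

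\subsection{From finite quotients back to periodic orbits}
An alternating group of high degree dies in any given finite quotient. The symmetries above therefore yield relations in every finite quotient of $\Aut(X)$. Call a subgroup of $\Aut(X)$ \emph{large} if it contains all alternating subgroups of sufficiently high degree. Subgroups of finite index and the commutator subgroup are examples. Our main technical result is the following.

\begin{thm*}[Theorem \ref{thm:congruence}]
Every large subgroup $G\leq\Aut(X)$ contains a nonabelian finite simple group $F$ with the following property. For every homomorphism $\pi$ from $G$ to a finite group there is an $n$ such that $\pi(k)$ commutes with $\pi(F)$ whenever $k\in G$ fixes all points of period at most $n$.
\end{thm*}

This is analogous to the centrality of the congruence kernel for arithmetic groups \cite{BMS}. One half of the proof is an extension theorem for embeddings of subshifts. Its closest predecessor is the work of Boyle and Krieger on extending conjugacies of subsystems \cite{BK}; the additional point here is that the extension lies in a prescribed large subgroup. The other half uses commutators of controlled permutations, a device familiar from Barrington's theorem and from Salo's work on gates \cite{Sal}.

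\subsection{The zeta function as a group invariant}
The congruence theorem lets us recognize the actions on long periodic orbits among the finite quotients of $G$ (Theorem \ref{thm:long}). A separate argument recovers the number of short orbits.

\begin{thm*}[Theorem \ref{thm:main}]
Let $X$ and $Y$ be mixing shifts of finite type, each with more than one point. If a large subgroup of $\Aut(X)$ is isomorphic to a large subgroup of $\Aut(Y)$, then $\zeta_X=\zeta_Y$. In particular, this holds if $\Aut(X)\cong\Aut(Y)$.
\end{thm*}

Thus the group determines the entropy and the number of orbits of every length. This answers the question of Boyle, Lind and Rudolph.

\begin{cor*}[Corollary \ref{cor:full}]
For distinct $m,n\geq2$, the automorphism groups of the full shifts on $m$ and on $n$ symbols are not isomorphic. They do not even have isomorphic subgroups of finite index.
\end{cor*}

\subsection{Future directions}
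We leave two natural questions open.
\begin{enumerate}
\item \textbf{Recovering the shift.} A shift and its inverse have the same automorphisms. Does $\Aut(X)$ determine $X$ up to conjugacy and inversion? We obtain bijections between periodic orbits, but do not show that they come from a continuous map.
\item \textbf{All finite quotients.} The congruence theorem says nothing about quotients that kill $F$. Describing them is necessary for computing the profinite completion of $\Aut(X)$.
\end{enumerate}

\subsection{Notation}
We abbreviate ``shift of finite type'' to SFT. Throughout, $X$ and $Y$ are mixing SFTs with more than one point, and $\sigma$ is the shift map, $(\sigma x)_i=x_{i+1}$. A \emph{code} is a continuous map that commutes with $\sigma$, and an \emph{embedding} is an injective code. A code $k$ has \emph{radius} $r$ if $k(x)_0$ depends only on $x_{[-r,r]}$.

For a subshift $W$ we write
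\begin{itemize}
\item $h(W)$ for its entropy and $B_\ell(W)$ for its set of words of length $\ell$,
\item $P_n(W)$ for the finite subshift of points of least period at most $n$,
\item $O_j(W)$ for the set of orbits of length $j$, and $o_j(W)$ for their number,
\item $p_j(W)$ for the number of points fixed by $\sigma^j$.
\end{itemize}
Thus $jo_j(W)\leq p_j(W)\leq|B_j(W)|$, and the zeta function is $\zeta_W(t)=\prod_j(1-t^j)^{-o_j(W)}$. We say that $W$ \emph{fits in} $X$ if $h(W)<h(X)$ and $o_j(W)\leq o_j(X)$ for all $j$. A set $M\subseteq W$ is \emph{$n$-separated} if $M\cap\sigma^iM=\emptyset$ for $0<i\leq n$.

\subsection{Background}\label{subsec:background}
We use the following standard facts, all of which can be found in \cite{LM}. A graph is \emph{essential} if each vertex lies on a bi-infinite path.
\begin{enumerate}
\item[(B1)] Every code has finite radius. Every SFT is conjugate to the edge shift of an essential graph. By passing to higher blocks, one can arrange that a given clopen set is determined by the zeroth edge, or that a given sub-SFT is the edge shift of an essential subgraph.
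\item[(B2)] If $Z$ is an SFT, then $1/\zeta_Z$ is a polynomial. Moreover, $o_j(X)\sim\lambda^j/j$, where $\lambda=e^{h(X)}>1$.
\item[(B3)] A proper subshift of $X$ has smaller entropy than $X$. In particular, a finite union of proper subshifts is proper.
\item[(B4)] (Williams \cite{Wil}.) Every conjugacy between edge shifts of essential graphs is a composite of graph isomorphisms, splitting codes and their inverses.
\item[(B5)] (Krieger \cite{Kri}.) Every subshift that fits in $X$ embeds in $X$.
\end{enumerate}
We also use that finite subshifts, disjoint unions of finitely many SFTs, embedded images of SFTs, and equalizers of codes defined on an SFT are SFTs.

\section{Edge shifts as bicategorical traces}\label{sec:trace}
In this section we describe the edge shift as a trace and use its generators to transport symmetries along embeddings.

\subsection{The edge shift trace}
Let $\Span$ be the following bicategory. Its objects are finite sets, and a $1$-cell $R\colon V\to V'$ is a finite set with maps to $V$ and $V'$. Its $2$-cells are the bijections over $V\times V'$. The composite of $R\colon V\to V'$ and $S\colon V'\to V''$ is $RS=R\times_{V'}S$, and $U_V$ is the unit. We suppress associators and unitors. A $1$-cell $A\colon V\to V$ is a directed graph with vertex set $V$, and we write $X_A$ for its edge shift.

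We take the presentation in \cite[Appendix C]{HR} as our definition.

\begin{defn}
The category $\biHH(\Span)$ has finite graphs as objects. It is generated by the $2$-cells and by isomorphisms $(R,S)\colon RS\to SR$. The relations say that $2$-cells compose as in $\Span$, that $(R,S)$ is natural in $R$ and $S$, and that
\[
(A,U)=\mathrm{id}_A,\qquad (R,ST)=(TR,S)\circ(RS,T).
\]
A \emph{trace} is a functor out of this category.
\end{defn}

\begin{prop}\label{prop:trace}
There is a trace that sends $A$ to $X_A$, lets $2$-cells act coordinatewise, and sends $(R,S)$ to
\[
\theta_{R,S}\colon X_{RS}\to X_{SR},\qquad (r_i,s_i)_{i\in\bZ}\mapsto(s_{i-1},r_i)_{i\in\bZ}.
\]
Every conjugacy between edge shifts of essential graphs lies in its image.
\end{prop}

\begin{proof}
The maps $\theta_{R,S}$ are natural conjugacies, and $\theta_{A,U}$ is the identity. Both sides of the last relation send $(r_i,s_i,t_i)_i$ to $(s_{i-1},t_{i-1},r_i)_i$. Hence we have a trace. Note also that
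\begin{equation}\label{eq:rotation}
\theta_{U,A}=\sigma^{-1},\qquad \theta_{R,S}^{-1}=\sigma\,\theta_{S,R}.
\end{equation}
A state splitting of $A$, or a renaming of its vertices, is given by a factorization $A\cong RS$. The new graph is $SR$, and the associated code is $\theta_{R,S}$ up to $2$-cells and a power of $\sigma$. The last claim now follows from (B4).
\end{proof}

\begin{rmk}
Ponto's axioms for a shadow would also require $\theta_{U,A}$ to be the identity, which fails here. We use only the presentation above.
\end{rmk}

We need Nasu's masking lemma \cite{Nas} in a form that keeps track of the given embedding.

\begin{lemma}\label{lem:masking}
Let $B$ be an essential graph and $\iota\colon X_B\to X$ an embedding. There are a graph $A$ containing $B$ and a conjugacy $X_A\to X$ that restricts to $\iota$.
\end{lemma}

\begin{proof}
Call a conjugacy $X_{C}\to X_{C'}$ \emph{extendable} if, for every graph $A\supseteq C$, it extends to a conjugacy $X_A\to X_{A'}$ for some graph $A'\supseteq C'$. Extendable conjugacies are closed under composition. They include the powers of $\sigma$ and the maps induced by $2$-cells.

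Consider $R\colon V\to V'$, $S\colon V'\to V$ and $A\supseteq RS$. Let $V_A$ be the vertex set of $A$, and $E$ its set of edges outside $RS$. Put
\[
R'=R\sqcup E\colon V_A\to V'\sqcup V_A,\qquad S'=S\sqcup U_{V_A}\colon V'\sqcup V_A\to V_A.
\]
Then $R'S'=A$, the graph $S'R'$ contains $SR$, and $\theta_{R',S'}$ extends $\theta_{R,S}$. So $\theta_{R,S}$ is extendable, and by \eqref{eq:rotation} so is its inverse. Thus every conjugacy in the image of the trace is extendable.

By (B1) we may assume that $X=X_{A_0}$ and $\iota(X_B)=X_{B_0}$ for an essential subgraph $B_0\subseteq A_0$. By Proposition \ref{prop:trace}, the conjugacy $\iota^{-1}\colon X_{B_0}\to X_B$ is extendable, which proves the lemma.
\end{proof}

\subsection{Decorated shifts}
Our universal examples arise by adjoining freely chosen labels to a subshift.

\begin{defn}
Let $Z$ be a subshift, $M\subseteq Z$ a clopen set and $q\geq2$. A position $i$ is \emph{marked} in $z$ if $\sigma^iz\in M$. The \emph{decorated shift} is
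\[
Z[M,q]=\{(z,a)\in Z\times\{1,\dots,q\}^{\bZ}\mid a_i=1\text{ unless $i$ is marked in $z$}\}.
\]
The group $\Alt(q)$ acts on it by permuting the labels at all marked positions simultaneously. The embedding $s_t\colon Z\to Z[M,q]$ puts the label $t$ at every marked position. We identify $Z$ with $s_1(Z)$.
\end{defn}

\begin{ex}\label{ex:tower}
Let $T_{d,q}$ be the decorated shift of a single orbit of length $d$, where $M$ is one point. It has entropy $(\log q)/d$. It has no orbits of length less than $d$, exactly $q$ of length $d$, and at most $q^{j/d}$ of length $j$.
\end{ex}

\begin{prop}\label{prop:lift}
Let $Z$ be an SFT. For every embedding $\iota\colon Z[M,q]\to X$ there is a homomorphism $\Alt(q)\to\Aut(X)$ that makes $\iota$ equivariant.
\end{prop}

\begin{proof}
Present $Z$ by an essential graph in which $M$ is determined by the zeroth edge. Replacing each marked edge by $q$ parallel edges gives a graph $B$ that presents $Z[M,q]$, on which $\Alt(q)$ acts by $2$-cells. Take $A\supseteq B$ as in Lemma \ref{lem:masking}. Extend these $2$-cells by the identity on the other edges of $A$, and apply the trace.
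\end{proof}

\section{Large subgroups and universal symmetries}\label{sec:large}
We now combine Proposition \ref{prop:lift} with an embedding theorem to construct automorphisms. We first set up the method and then give three applications.

\subsection{Embedding the universal examples}

\begin{defn}
A subgroup $G\leq\Aut(X)$ is \emph{large} if, for all sufficiently large $q$, every homomorphism $\Alt(q)\to\Aut(X)$ has image in $G$. An integer $q\geq5$ with this property is \emph{admissible} for $G$.
\end{defn}

\begin{ex}\label{ex:large}
The group $\Aut(X)$ and its commutator subgroup are large. A subgroup $N$ of finite index in a large group $G$ is large, since the simple group $\Alt(q)$ acts trivially on $G/N$ once $q$ is large.
\end{ex}

The next lemma is a form of Krieger's marker lemma \cite{Kri}.

\begin{lemma}\label{lem:marker}
Let $W$ be a subshift and $U\subseteq W$ a clopen set disjoint from $P_n(W)$. There is an $n$-separated clopen set $M\subseteq U$ with $U\subseteq\bigcup_{|i|\leq n}\sigma^iM$. In particular, some $n$-separated clopen set meets exactly the orbits outside $P_n(W)$.
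\end{lemma}

\begin{proof}
By compactness, $U$ is a union of $n$-separated clopen sets $U_1,\dots,U_s$. Put $M_0=\emptyset$ and
\[
M_k=M_{k-1}\cup\Big(U_k\setminus\bigcup_{|i|\leq n}\sigma^iM_{k-1}\Big),
\]
and take $M=M_s$. For the last claim, $P_n(W)$ is an SFT, so its complement in $W$ is the union of the translates of a clopen set $U$.
\end{proof}

We also need a relative form of (B5). It follows from Krieger's method, and we claim no novelty for it. A proof is given in Appendix \ref{app:embedding}.

\begin{thm}\label{thm:relative}
If $W$ fits in $X$, then every embedding of a subshift $W_0\subseteq W$ into $X$ extends to an embedding of $W$.
\end{thm}

\begin{lemma}\label{lem:room}
Fix $q\geq2$ and a proper subshift $Z\subset X$. The following hold for all sufficiently large $n$.
\begin{enumerate}
\item If $Z'\subseteq X$ is a union of at most two embedded copies of $Z$, and $M\subseteq Z'$ is clopen and $n$-separated, then $Z'[M,q]$ fits in $X$.
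\item If $d\geq n$, then $h(T_{d,q})<h(X)$ and $o_j(T_{d,q})\leq o_j(X)/2$ for all $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $Z$ is nonempty. Choose $\varepsilon>0$ with $h(Z)+2\varepsilon<h(X)$. By (B2), for large $n$ we have $(\log q)/n<\varepsilon$ and
\[
2\max\{1,p_j(Z)\}\,e^{\varepsilon j}\leq o_j(X)\qquad\text{for all }j\geq n.
\]
Part (2) follows from Example \ref{ex:tower}. In (1), marked positions have density at most $1/n$. Hence $h(Z'[M,q])\leq h(Z)+\varepsilon$ and $p_j(Z'[M,q])\leq2p_j(Z)e^{\varepsilon j}$. This settles the entropy and the orbits of length $j>n$. Points of period at most $n$ have no marked positions, so $o_j(Z'[M,q])=o_j(Z')\leq o_j(X)$ for $j\leq n$.
\end{proof}

\begin{cor}\label{cor:method}
Let $G$ be large and $q$ admissible. Let $Z$ be an SFT such that $Z[M,q]$ fits in $X$. Then every embedding of a subshift of $Z[M,q]$ into $X$ extends to an embedding of $Z[M,q]$ that is equivariant for some homomorphism $\Alt(q)\to G$.
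\end{cor}

\begin{proof}
Combine Theorem \ref{thm:relative} and Proposition \ref{prop:lift}.
\end{proof}

\begin{rmk}
This resembles the universal invariance method of \cite{HR}. To obtain an element of $G$ with given behavior, we find a decorated shift in which a permutation of labels has that behavior, check that it fits, and transport the permutation to $X$.
\end{rmk}

\subsection{Three applications}
Let $\rho_n\colon\Aut(X)\to\Sym(O_n(X))$ be the action on orbits of length $n$. For $G=\Aut(X)$, the first application goes back to \cite{BLR}.

\begin{prop}\label{prop:alternating}
If $G$ is large, then $\rho_n(G)$ contains $\Alt(O_n(X))$ for all large $n$.
\end{prop}

\begin{proof}
Fix an admissible $q$, let $n$ be large, and choose any distinct $\gamma_1,\dots,\gamma_q\in O_n(X)$. Let $Z=P_n(X)\setminus(\gamma_2\cup\dots\cup\gamma_q)$, and let $M$ consist of one point of $\gamma_1$. For $j\leq n$, the shift $Z[M,q]$ has as many orbits of length $j$ as $X$, and its remaining points lie in $T_{n,q}$. So it fits in $X$ by Lemma \ref{lem:room}(2).

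Identify $P_n(Z[M,q])$ with $P_n(X)$, using the identity on $Z$ and sending $s_t(\gamma_1)$ to $\gamma_t$. Corollary \ref{cor:method} gives a copy of $\Alt(q)$ in $G$ that permutes the $\gamma_t$ in the standard way and fixes the other orbits of length $n$. Hence $\rho_n(G)$ contains every $3$-cycle.
\end{proof}

For $H\leq\Aut(X)$, let $\Fix(H)$ be the subshift of points fixed by $H$.

\begin{prop}\label{prop:fixed}
Let $G$ be large. The following holds for all large $n$. If $Z\subseteq X$ is an SFT that contains all orbits of length less than $n$, and $o_j(Z)\leq o_j(X)/2$ for $j\geq n$, then $Z=\Fix(H)$ for a finitely generated perfect subgroup $H\leq G$.
\end{prop}

\begin{proof}
Fix an admissible $q$, and let $n$ satisfy Lemma \ref{lem:room}(2). Note that $Z$ is proper. We claim that every $x\notin Z$ is moved by a copy of $\Alt(q)$ in $G$ that fixes $Z$ pointwise. By Corollary \ref{cor:method}, it suffices to find an SFT $W\subseteq X$ containing $Z$ and $x$, and a clopen neighborhood $M$ of $x$ in $W$ disjoint from $Z$, such that $W[M,q]$ fits in $X$.

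If $x$ is periodic, its least period $d$ is at least $n$. Let $W$ be the union of $Z$ and the orbit of $x$, and let $M=\{x\}$. Then $W[M,q]=Z\sqcup T_{d,q}$ fits.

If $x$ is not periodic and its orbit is not dense, then by (B3) some word of $X$ occurs neither in $Z$ nor in $x$. Forbid this word to define $W$. Small neighborhoods of $x$ are as well separated as we wish, so Lemma \ref{lem:room}(1) provides $M$.

If $x$ has dense orbit, then every nontrivial automorphism moves it. In this case we use the group already constructed for some periodic point outside $Z$. This proves the claim.

Since $Z$ is an SFT, $X\setminus Z$ is the union of the translates of a compact set. The set of points moved by a subgroup is open and shift-invariant. Hence finitely many of our copies of $\Alt(q)$ suffice, and they generate the required $H$.
\end{proof}

In the third application it is essential that $n$ does not depend on the embedding.

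\begin{thm}\label{thm:extension}
Let $N\leq\Aut(X)$ be large and $Z\subset X$ a proper SFT. There is an $n$ such that every embedding $\varphi\colon Z\to X$ that is the identity on $P_n(Z)$ is the restriction of an element of $N$.
\end{thm}

\begin{proof}
Let $q$ be admissible for $N$, take $n$ as in Lemma \ref{lem:room}(1), and put $P=P_n(Z)$. Call two embeddings $\alpha,\beta\colon Z\to X$ \emph{transverse} if both are the identity on $P$ and $\alpha(Z)\cap\beta(Z)=P$.

We first show that transverse embeddings satisfy $\beta=g\alpha$ for some $g\in N$. By Lemma \ref{lem:marker}, choose an $n$-separated clopen set $M\subseteq Z$ that meets exactly the orbits outside $P$. In $Z[M,q]$, the embeddings $s_1$ and $s_2$ agree on $P$, and their images meet only there. Thus $\alpha$ and $\beta$ together define an embedding of $s_1(Z)\cup s_2(Z)$ into $X$. Apply Corollary \ref{cor:method}. The $3$-cycle $(1\,2\,3)$ carries $s_1$ to $s_2$, so its image in $N$ carries $\alpha$ to $\beta$.

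Now let $Z'=Z\cup\varphi(Z)$. Embeddings preserve least periods, so $P_n(Z')=P$. Choose an $n$-separated clopen set $M'\subseteq Z'$ that meets exactly the orbits outside $P$. By Lemma \ref{lem:room}(1) and Theorem \ref{thm:relative}, the inclusion of $Z'$ extends to an embedding $\iota\colon Z'[M',q]\to X$. The embedding $\chi=\iota s_2|_Z$ is the identity on $P$, and $\chi(Z)\cap Z'=P$. It is therefore transverse both to the inclusion of $Z$ and to $\varphi$. Applying the previous paragraph twice completes the proof.
\end{proof}

\section{Finite quotients vs.\ periodic points}\label{sec:congruence}
In this section we prove the congruence theorem. We first show that, in any finite quotient, a certain simple subgroup is centralized by the pointwise stabilizer of a proper subshift. Theorem \ref{thm:extension} then replaces that subshift by finitely many periodic orbits.

\subsection{Controlled permutations}
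Fix a large subgroup $G$ and an admissible $q$. For large $d$, the shift $T_{d,2q+1}$ embeds in $X$. By Lemma \ref{lem:masking} we may therefore assume that $X=X_A$, where $A$ has distinct parallel edges
\[
e_1,\dots,e_q,\quad u_1,\dots,u_q,\quad v,
\]
all of which occur in $X$. Let $\bar A$ be the graph obtained by identifying $e_1,\dots,e_q$ to one edge $e$. Write $x\mapsto\bar x$ for the induced map onto $\bar X=X_{\bar A}$, and put
\[
D=\{\bar x\in\bar X\mid\bar x_0=e\}.
\]
To \emph{relabel} $x$ at a position is to replace an edge $e_a$ there by an edge $e_b$. Relabeling does not change $\bar x$.

\begin{defn}
For a clopen set $C\subseteq D$ and $f\in\Alt(q)$, the automorphism $f_C$ replaces $e_a$ by $e_{f(a)}$ at every position $i$ with $\sigma^i\bar x\in C$. We write $F_C$ for the image of the homomorphism $f\mapsto f_C$, and put $F=F_D$.
\end{defn}

Each $F_C$ lies in $G$, and $F\cong\Alt(q)$. We have
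\begin{equation}\label{eq:control}
[f_C,g_{C'}]=[f,g]_{C\cap C'},\qquad f_{C\sqcup C'}=f_Cf_{C'}.
\end{equation}
For the rest of the section, $\pi$ is a homomorphism from $G$ to a finite group.

\begin{lemma}\label{lem:support}
There is a proper SFT $\bar Z\subset\bar X$ such that $\pi(f_C)=\pi(f_D)$ for all $f\in\Alt(q)$ and all clopen sets $C$ with $D\cap\bar Z\subseteq C\subseteq D$.
\end{lemma}

\begin{proof}
Call $C$ \emph{null} if $\pi(F_C)=1$. Since $\Alt(q)$ is perfect, \eqref{eq:control} shows that clopen subsets and finite unions of null sets are null. Let $S\subseteq D$ be the set of points with no null neighborhood. By compactness, every clopen set disjoint from $S$ is null. Hence $\pi(f_C)=\pi(f_D)$ whenever $S\subseteq C$.

Disjoint sets that are not null give commuting nonabelian subgroups $\pi(F_C)$, which are necessarily distinct. A finite group has finitely many subgroups, so $S$ is finite. It remains to place $S$ in a proper SFT.

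For $l\geq1$, let $t_l$ apply the cycle $(u_1\,u_2\,u_3)$ at every position $i$ with $x_{i+l}=v$. It lies in a homomorphic image of $\Alt(q)$, hence in $G$. The same rule defines an automorphism of $\bar X$ that preserves $D$, and $t_lf_Ct_l^{-1}=f_{t_lC}$. Therefore $t_l$ permutes $S$.

If $l$ and $l'-l$ are large, then by mixing some point has $x_0=u_1$, $x_l=v$ and $x_{l'}=u_1$. On its image in $\bar X$, the maps $t_l$ and $t_{l'}$ differ. So infinitely many $t_l$ are distinct on $\bar X$, and two of these agree on $S$. Take $\bar Z$ to be their equalizer.
\end{proof}

Let $Z\subset X$ be the preimage of $\bar Z$. It is a proper SFT, and relabeling a word of $Z$ gives a word of $Z$.

\begin{prop}\label{prop:local}
If $k\in G$ fixes $Z$ pointwise, then $\pi(k)$ commutes with $\pi(F)$.
\end{prop}

\begin{proof}
Let $k$ and $k^{-1}$ have radius $r$. Both leave the coordinate $x_i$ unchanged whenever $x_{[i-r,i+r]}$ is a word of $Z$. Put
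\[
C_s=\{\bar x\in D\mid\bar x_{[-s,s]}\text{ is a word of }\bar Z\},\qquad I_s(x)=\{i\mid\sigma^i\bar x\in C_s\}.
\]

We first observe that $k^{\pm1}$ commutes with any relabeling of $x$ at positions in $I_{2r}(x)$. Indeed, consider a coordinate within distance $r$ of a relabeled position. Its window of radius $r$ is a word of $Z$ before and after relabeling, so $k^{\pm1}$ leaves that coordinate unchanged in both cases. The windows of all other coordinates are unaffected by the relabeling.

For $f\in\Alt(q)$, put $f'=kf_{C_{3r}}k^{-1}$. By the observation applied to $k^{-1}x$, the automorphism $f'$ relabels $x$ by $f$ exactly at the positions in
\[
I'(x)=I_{3r}(k^{-1}x).
\]
If $x$ or $k^{-1}x$ restricts to a word of $Z$ on an interval, then the two points agree on that interval, except possibly at its first and last $r$ positions. Hence
\[
I_{4r}(x)\subseteq I'(x)\subseteq I_{2r}(x).
\]

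Relabeling $x$ at positions in $I_{2r}(x)$ changes none of these three sets. For the outer two, this holds because $\bar x$ is unchanged. For $I'(x)$, it holds because $\overline{k^{-1}x}$ is unchanged, by the observation. Commutators can therefore be computed one position at a time, and we obtain
\[
[f',g_{C_{2r}}]=[f,g]',\qquad [f',g_{C_{4r}}]=[f,g]_{C_{4r}}.
\]
By Lemma \ref{lem:support}, $\pi(g_{C_s})=\pi(g_D)$ for every $s$. The two left-hand sides thus have the same image, so $\pi([f,g]')=\pi([f,g]_D)$. As $\Alt(q)$ is perfect, $\pi(f')=\pi(f_D)$ for all $f$. On the other hand, $\pi(f')=\pi(k)\pi(f_D)\pi(k)^{-1}$ by the same lemma.
\end{proof}

\subsection{The congruence theorem}
Let $K_n\leq G$ be the normal subgroup of elements that fix $P_n(X)$ pointwise.

\begin{thm}\label{thm:congruence}
For every homomorphism $\pi$ from $G$ to a finite group there is an $n$ such that $\pi(K_n)$ commutes with $\pi(F)$.
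\end{thm}

\begin{proof}
Let $Z$ be as above. The subgroup $N=\ker\pi$ is large by Example \ref{ex:large}. Take $n$ as in Theorem \ref{thm:extension}. For $k\in K_n$ there is $g\in N$ with $g|_Z=k|_Z$. Then $g^{-1}k$ fixes $Z$ pointwise, so $\pi(k)=\pi(g^{-1}k)$ commutes with $\pi(F)$ by Proposition \ref{prop:local}.
\end{proof}

\section{Recovering the zeta function}\label{sec:zeta}
Throughout this section, $\Phi\colon G\to G'$ is an isomorphism between large subgroups $G\leq\Aut(X)$ and $G'\leq\Aut(Y)$. We treat long and short orbits in turn.

\begin{rmk}\label{rmk:perfect}
A group of automorphisms that preserves a periodic orbit acts on it by powers of $\sigma$. If the group is perfect, it therefore fixes the orbit pointwise.
\end{rmk}

\subsection{Long orbits}

\begin{thm}\label{thm:long}
For all large $n$ there is a $\Phi$-equivariant bijection $O_n(X)\to O_n(Y)$.
\end{thm}

\begin{proof}
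Let $F\leq G$ be the subgroup of Section \ref{sec:congruence}, and let $n$ be large. Put $m=o_n(Y)\geq7$, and let $\pi=\rho_n\Phi$ be the action of $G$ on $O_n(Y)$. By Proposition \ref{prop:alternating}, its image $Q$ is $\Alt(m)$ or $\Sym(m)$. Every nontrivial normal subgroup of $Q$ contains $\Alt(m)$ and has trivial centralizer in $Q$.

The subshift $\Fix(\Phi F)$ is proper, so by (B2) and (B3) it misses an orbit of every large length. By Remark \ref{rmk:perfect}, $\pi(F)\neq1$. Theorem \ref{thm:congruence} gives an $l$ for which the normal subgroup $\pi(K_l)$ commutes with $\pi(F)$. Hence $\pi(K_l)=1$.

Let $R_j\leq G$ be the kernel of the action on $O_j(X)$, and put $R=R_1\cap\dots\cap R_l$. The group $R/K_l$ is abelian, so $\pi(R)$ is an abelian normal subgroup of $Q$ and is trivial. Suppose that $\pi(R_j)\neq1$ for all $j\leq l$. Then each of these groups contains the perfect group $\Alt(m)$. The commutator of two normal subgroups lies in their intersection, so by induction $\pi(R)$ contains $\Alt(m)$, a contradiction.

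Thus $\pi$ factors through the action on $O_j(X)$ for some $j=j(n)$. As $o_j(X)!\geq m!/2$, we have $j(n)\to\infty$. So for large $n$, the image of $G$ in $\Sym(O_j(X))$ is an alternating or symmetric group of degree at least $7$. Its proper quotients are abelian, so it maps isomorphically onto $Q$. An isomorphism between such groups is induced by a bijection of the underlying sets. This gives a $\Phi$-equivariant bijection $O_{j(n)}(X)\to O_n(Y)$.

It remains to show that $j(n)=n$. Applying the same argument to $\Phi^{-1}$, we see that the sequences $o_n(X)$ and $o_n(Y)$ take the same values, with finitely many exceptions. By (B2), both are eventually strictly increasing. Hence there is an integer $c$ with $j(n)=n+c$ for all large $n$. By (B2) again,
\[
e^{(n+c)h(X)}\sim e^{nh(Y)}.
\]
This forces $h(X)=h(Y)$ and $c=0$.
\end{proof}

\subsection{Short orbits}
Theorem \ref{thm:long} determines the zeta function up to finitely many factors $(1-t^j)^{\pm1}$. To remove this ambiguity, we place all short orbits in a subshift whose zeta function has no poles on the unit circle.

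\begin{lemma}\label{lem:test}
For every $n$ there is an SFT $Z\subseteq X$ such that
\begin{enumerate}
\item $Z$ contains all orbits of $X$ of length less than $n$,
\item $o_j(Z)\leq o_j(X)/2$ for $j\geq n$, and
\item the polynomial $1/\zeta_Z$ has no roots on the unit circle.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ell\geq n$. For each orbit of $X$ of length $d<n$, form a graph from one cycle of length $d$ and three cycles of length $\ell$, joined at a vertex. Its reciprocal zeta function is $1-t^d-3t^\ell$, which does not vanish for $|t|=1$. Its only orbit of length less than $\ell$ is the $d$-cycle.

This graph has at most $4\ell$ vertices. Its spectral radius $\mu$ satisfies $\mu^{-d}+3\mu^{-\ell}=1$, so $\mu\to1$ as $\ell\to\infty$. For $j\geq\ell$, it has at most $4\ell\mu^j/j\leq4\mu^j$ orbits of length $j$.

Let $Z$ be the edge shift of the disjoint union of these graphs, whose number does not depend on $\ell$. For large $\ell$, it satisfies (2) and (3), has entropy less than $h(X)$, and has $o_j(Z)=o_j(X)$ for $j<n$. It embeds in $X$ by (B5), and then (1) follows by counting.
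\end{proof}

\begin{thm}\label{thm:main}
If a large subgroup of $\Aut(X)$ is isomorphic to a large subgroup of $\Aut(Y)$, then $\zeta_X=\zeta_Y$.
\end{thm}

\begin{proof}
Choose $n$ so that Proposition \ref{prop:fixed} holds for both $G$ and $G'$, and Theorem \ref{thm:long} holds for all lengths $j\geq n$. Put $\delta_j=o_j(Y)-o_j(X)$, so that $\delta_j=0$ for $j\geq n$.

Take $Z$ as in Lemma \ref{lem:test}. By Proposition \ref{prop:fixed}, $Z=\Fix(H)$ for a finitely generated perfect subgroup $H\leq G$. Since $\Phi H$ is finitely generated, $Z'=\Fix(\Phi H)\subseteq Y$ is an SFT. Theorem \ref{thm:long} and Remark \ref{rmk:perfect} give $o_j(Z')=o_j(Z)$ for $j\geq n$. Therefore
\[
\frac1{\zeta_{Z'}(t)}=\frac1{\zeta_Z(t)}\prod_{j<n}(1-t^j)^{o_j(Z')-o_j(X)}.
\]
The left-hand side is a polynomial, and $1/\zeta_Z$ does not vanish at roots of unity. Taking the order of vanishing at a primitive $d$-th root of unity gives
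\[
0\leq\sum_{j<n,\ d\mid j}\big(o_j(Z')-o_j(X)\big)\leq\sum_{j<n,\ d\mid j}\delta_j.
\]
Exchanging $X$ and $Y$ shows that the last sum is also at most $0$. It thus vanishes for every $d$, and downward induction on $d$ gives $\delta_d=0$ for all $d$.
\end{proof}

\begin{cor}\label{cor:full}
For distinct $m,n\geq2$, the automorphism groups of the full shifts on $m$ and on $n$ symbols are not isomorphic. They have no isomorphic subgroups of finite index, and their commutator subgroups are not isomorphic.
\end{cor}

\begin{proof}
All these groups are large by Example \ref{ex:large}, and the full shift on $n$ symbols has zeta function $1/(1-nt)$.
\end{proof}

\appendix

\section{The relative embedding theorem: the proof}\label{app:embedding}
We prove Theorem \ref{thm:relative} by the marker method of \cite{Kri}. The new code agrees with the given one along long stretches that resemble $W_0$, and stores everything else in marked blocks.

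Let $W$ fit in $X$, and let $\alpha\colon W_0\to X$ be an embedding. Write $X=X_A$, where the adjacency matrix satisfies $A^c>0$. For each ordered pair of vertices, fix a path of length $c$ between them. We call these paths \emph{connectors}.

\begin{lemma}\label{lem:aux}
There is a proper subshift $X'\subset X$ that contains $\alpha(W_0)$ and satisfies $h(X')>h(W)$ and $o_j(X')\geq o_j(W)$ for all $j$.
\end{lemma}

\begin{proof}
Choose a closed path $\gamma$ that is absent from some periodic point of $X$. Consider the bi-infinite concatenations of closed paths of length $\ell$ that begin with $\gamma$. They form a subshift $X_\ell$, which is proper because $\gamma$ occurs in each of its points. By the Perron--Frobenius theorem, $h(X_\ell)\to h(X)$. Let $\beta\colon W\to X$ be an embedding given by (B5), and take $X'=\alpha(W_0)\cup\beta(W)\cup X_\ell$ for large $\ell$. It is proper by (B3).
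\end{proof}

Fix a word $f$ of $X$ that does not occur in $X'$. A word that does not contain $f$ is \emph{$f$-free}.

\begin{lemma}\label{lem:word}
There are an integer $b$ and a word $\mathbf m$ of $X$ such that $|\mathbf m|>2b+c$, every subword of $\mathbf m$ of length $b$ contains $f$, and $\mathbf m$ has no period between $1$ and $b+c$.
\end{lemma}

\begin{proof}
Take two distinct closed paths of equal length at the same vertex, both containing $f$. They have uncountably many bi-infinite concatenations, so one of these, say $y$, is not periodic. For some $b$, every subword of $y$ of length $b$ contains $f$. For each $1\leq d\leq b+c$ there is an $i$ with $y_i\neq y_{i+d}$. A sufficiently long central subword of $y$ therefore has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:relative}]
\emph{Constants.} Put $k=|\mathbf m|+2c$. Since $h(W)<h(X')$, there is $L\geq k+b$ such that
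\[
|B_\ell(W)|\leq|B_{\ell-k}(X')|\qquad\text{for all }\ell\geq L.
\]
The subshift $W_1=W_0\cup P_L(W)$ is obtained from $W_0$ by adding finitely many periodic orbits. By Lemma \ref{lem:aux}, $\alpha$ extends to an embedding $W_1\to X'$, again denoted $\alpha$. Let $\alpha$ and its inverse have radius $r$, and put $R=4r+|f|+2$. Choose $T>L+r$ such that
\[
|B_{T+r}(W)|\leq|B_{T-k}(X')|\leq|B_{T-2c}(X')|.
\]
Fix injections realizing these inequalities. We use them to \emph{encode} words of $W$ by words of $X'$.

\emph{Markers.} The clopen set $U=\{w\in W\mid w_{[0,R)}\notin B_R(W_1)\}$ is disjoint from $W_1$, hence from $P_L(W)$. Let $M\subseteq U$ be the $L$-separated set given by Lemma \ref{lem:marker}. For $w\in W$, the positions $i$ with $\sigma^iw\in M$ cut $\bZ$ into intervals $[i,j)$ of length greater than $L$, possibly infinite in one or both directions. A subword of $w$ of length $R$ that starts at distance greater than $L$ from all marked positions is a word of $W_1$.

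\emph{The code.} We define the image of $w$ on each interval. The symbol $*$ denotes the connector between the two adjacent words.
\begin{itemize}
\item If $\ell=j-i\leq3T$, write $\mathbf m*a*$ on $[i,j)$, where $a\in B_{\ell-k}(X')$ encodes $w_{[i,j)}$.
\item If $j-i>3T$, apply the local rule of $\alpha$ on $[i+T,j-T)$. On $[i,i+T)$ write $\mathbf m*a*$, where $a\in B_{T-k}(X')$ encodes $w_{[i,i+T+r)}$. On $[j-T,j)$ write $*\,a'*$, where $a'\in B_{T-2c}(X')$ encodes $w_{[j-T-r,j)}$. At an infinite end, omit the corresponding block.
\end{itemize}

In the second case, every subword of $w_{[i+T-r,j-T+r)}$ of length at most $R$ is a word of $W_1$, since $T>L+r$. By the choice of $R$, the output on $[i+T,j-T)$ is therefore defined, is an $f$-free path, and determines $w$ on $[i+T+r,j-T-r)$.

The whole output is a bi-infinite path in $A$. Each of its coordinates depends on a bounded window of $w$, by a rule that commutes with the shift. So we have defined a code $W\to X$. It extends $\alpha$, since points of $W_0$ have no marked positions.

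\emph{Injectivity.} The output consists of $f$-free words of length at least $b$, separated by blocks of the form $*$ or $*\,\mathbf m\,*$. Any occurrence of $\mathbf m$ meets each of these $f$-free words in fewer than $b$ symbols. It therefore lies within distance $b$ of a single separating block. Since $|\mathbf m|>2b+c$, that block is $*\,\mathbf m\,*$, and the occurrence is displaced from the written copy of $\mathbf m$ by at most $b+c$. By Lemma \ref{lem:word}, the displacement is zero.

Thus the output determines the marked positions, and hence which rule was used on each interval. In both cases it then determines $w$ on that interval, so the code is injective.
\end{proof}

\end{document}
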